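# The $f$-vectors of 4-polytopes are additive up to a subpolynomial error

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ziegler proved that the sum of two $f$-vectors of 4-polytopes is within $O(n^{2/3})$ of an $f$-vector. The incidence bound of Edelsbrunner and Sharir reduces this to $O(n^{1/3})$. We reduce the error to $\exp(O(\sqrt{\log n\log\log n}))=n^{o(1)}$, where $n$ is the smallest entry of the resulting $f$-vector. The main step shows that a 4-polytope with $N$ vertices and facets in total has $N^{1+o(1)}$ vertex–facet incidences; the previous bound was $O(N^{4/3})$. We also obtain exact additivity when one summand is arbitrary and the other points into the interior of the limit cone and exceeds a subpolynomial size.

## 1. Introduction

For a convex 4-polytope $P$, let $f(P)=(f_0,f_1,f_2,f_3)$ be its $f$-vector and $f_{03}(P)$ its number of vertex–facet incidences. Put

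$$\mu(P)=\min_i f_i(P)=\min(f_0,f_3),\qquad a\boxplus'' b=a+b-(1,0,0,1).$$

### Previous results

Ziegler [Z3, §6] proved that for any 4-polytopes $P',P''$ there is a 4-polytope $Q$ with

$$|f_i(Q)-f_i(P')-f_i(P'')|<12f_i(Q)^{2/3}+33\qquad(0\le i\le3).$$

He conjectured that the set of $f$-vectors of 4-polytopes is closed under $\boxplus''$. His proof finds a small facet in each summand or its dual, using the Kővári–Sós–Turán bound for $f_{03}$.

A stronger bound is known:

$$f_{03}=O\big((f_0f_3)^{2/3}+f_0+f_3\big).\tag{1}$$

It goes back to Edelsbrunner and Sharir [ES], and also follows from the point–halfspace bound of Chan and Har-Peled [CH]. Inserting (1) into Ziegler's argument gives error $O(\mu(Q)^{1/3})$. It also bounds the *fatness* $(f_1+f_2)/(f_0+f_3)$ by $O(\mu^{1/3})$. To my knowledge, these are the best bounds available from earlier work.

The fattest known 4-polytopes have fatness approaching 9 [Z2]; see [H] for a recent account. Strongly regular cellular 3-spheres with $n$ vertices can have fatness $\Omega(n^{1/12})$ [EKZ].

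### New results

For $n\ge3$, write
$$\ell(n)=\sqrt{\log n\,\log\log n}.$$
The following theorems hold with an absolute constant $C$, which we do not optimize.

**Theorem 1.** For any 4-polytopes $P',P''$ there is a 4-polytope $Q$ with

$$0\le f_i(Q)-\big(f(P')\boxplus''f(P'')\big)_i\le e^{C\ell(\mu(Q))}\qquad(0\le i\le3).$$

In particular, $|f_i(Q)-f_i(P')-f_i(P'')|=O_\varepsilon(\mu(Q)^\varepsilon)$ for every $\varepsilon>0$.

For a set $V$ of vertices and a set $\mathcal F$ of facets, let $I(V,\mathcal F)$ be the number of pairs $(v,F)\in V\times\mathcal F$ with $v\in F$.

**Theorem 2.** Let $V$ and $\mathcal F$ be sets of vertices and facets of a 4-polytope, and let $N\ge\max(3,|V|+|\mathcal F|)$. Then

$$I(V,\mathcal F)\le N e^{C\ell(N)}.$$

Let $H=\{w\in\mathbb R^4:w_0-w_1+w_2-w_3=0\}$ be the Euler hyperplane. A *limit direction* is a limit of vectors $f(P_k)/|f(P_k)|$ with $|f(P_k)|\to\infty$. Let $\Gamma\subset H$ be the cone of nonnegative multiples of limit directions. It is convex [Z3] and three-dimensional (see Section 6).

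**Theorem 3.** Let $\Gamma_0$ be a closed cone such that $\Gamma_0\setminus\{0\}$ lies in the interior of $\Gamma$ relative to $H$. There is a constant $c(\Gamma_0)$ with the following property. If $P$ is any 4-polytope and $w\in\Gamma_0\cap\mathbb Z^4$ satisfies

$$|w|\ge c(\Gamma_0)\,e^{C\ell(\mu(P))},$$

then $f(P)+w$ and $f(P)\boxplus''w$ are $f$-vectors of 4-polytopes.

Thus Ziegler's conjecture holds for every pair $P,P''$ for which $f(P'')$ is such a vector $w$. We do not settle the full conjecture, or the question whether fatness is bounded.

### Outline

Theorem 2 is proved in two stages. Sections 2 and 3 reduce, at polylogarithmic cost, to configurations in which all vertices lie on one side of all facets in a planar projection. Section 4 treats these configurations. It shows that each vertex has a short list of facets, computed by binary searches, such that each facet is on the lists of all but a few of its vertices.

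Sections 5 and 6 deduce Theorems 1 and 3, using the modification and gluing operations of Ziegler [Z3] and Eckhoff [E].

## 2. Two partition lemmas

Throughout Sections 2–4, assume $|V|+|\mathcal F|\le N$ and put
$$L=\lceil\log_2N\rceil+1.$$

A *rectangle* is a set $V'\times\mathcal F'$ with $V'\subseteq V$ and $\mathcal F'\subseteq\mathcal F$. All our partitions are into nonempty rectangles. A partition has *load* at most $\rho$ if each $v$ and each $F$ occurs in at most $\rho$ rectangles. In that case

$$\sum_{V'\times\mathcal F'}(|V'|+|\mathcal F'|)\le\rho N.$$

If every rectangle is partitioned further with load at most $\rho'$, the resulting partition has load at most $\rho\rho'$.

The first lemma is the standard dyadic decomposition from range searching. Related decompositions are used for incidence problems in [BCSTT, CH].

**Lemma 4.** Let $\alpha:V\to\mathbb R$ and $\beta:\mathcal F\to\mathbb R$. There is a partition of $V\times\mathcal F$ of load at most $L$ such that the sign ($-$, $0$ or $+$) of $\alpha(v)-\beta(F)$ is constant on each rectangle.

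*Proof.* Let $T$ be the set of all values of $\alpha$ and $\beta$. If $|T|=1$, use one rectangle. Otherwise split $T$ into a lower and an upper part, each of size at most $\lceil|T|/2\rceil$. This splits $V$ into $V^-,V^+$ and $\mathcal F$ into $\mathcal F^-,\mathcal F^+$.

The sign is constant on $V^-\times\mathcal F^+$ and on $V^+\times\mathcal F^-$. Recurse on the other two rectangles, which share no $v$ and no $F$. There are at most $L$ levels, and each element occurs in at most one output rectangle per level. ∎

**Lemma 5.** Suppose that real numbers $\alpha(v),q_v,\beta(F),y_F$ satisfy

$$M(v,F):=\alpha(v)+\beta(F)+q_vy_F\ge0\quad\text{on }V\times\mathcal F.$$

There is a partition of load at most $L$ such that each rectangle has constants $c,d$ for which

$$M(v,F)\ge|y_F-c|\,|q_v-d|$$

throughout that rectangle.

*Proof.* If $\mathcal F=\{F\}$, take $c=y_F$. Otherwise choose a median $c$ and split $\mathcal F$ into parts $\mathcal F^-,\mathcal F^+$ of size at most $\lceil|\mathcal F|/2\rceil$, with $y_F\le c$ on the first and $y_F\ge c$ on the second.

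Let $v^*$ minimize $\alpha(v)+q_vc$, and put $d=q_{v^*}$. For every pair,

$$M(v,F)\ge M(v,F)-M(v^*,F)=\alpha(v)-\alpha(v^*)+(q_v-d)y_F\ge(q_v-d)(y_F-c).$$

Let $V^-=\{v:q_v<d\}$ and $V^+=V\setminus V^-$. The required inequality holds on $V^-\times\mathcal F^-$ and on $V^+\times\mathcal F^+$. Recurse on the other two rectangles. The load is bounded as in Lemma 4. ∎

## 3. Reduction to one-sided rectangles

Let $P$ be a 4-polytope. Choose generic linear coordinates $(x,y,u,z)$, and let $\pi$ be the projection to the $(x,y)$-plane. We may assume that

- distinct vertices have distinct $x$-coordinates;
- no three vertices have collinear images under $\pi$;
- no facet is parallel to the $z$-axis.

The second condition is possible because no three vertices of a polytope are collinear.

Call a facet $F$ *lower* if its defining inequality can be written as $h_F\ge0$, where

$$h_F=z+t_Fu+q_Fy+(\text{an affine function of }x).$$

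Distinct lower facets are not parallel, so by genericity their numbers $t_F$ are distinct. We call $t_F$ the *time* of $F$. Replacing $z$ by $-z$ turns the other facets into lower facets. It therefore suffices to prove Theorem 2 when $\mathcal F$ consists of lower facets. We also discard the vertices of $V$ that lie in no member of $\mathcal F$.

**Definition.** A rectangle is *one-sided* if there is $\epsilon\in\{1,-1\}$ such that every pair $(v,F)$ in it, incident or not, satisfies

1. $\min_Fx<x(v)<\max_Fx$;
2. $\epsilon\,(y(p)-y(v))\ge0$ for every point $p\in F$ with $x(p)=x(v)$.

**Proposition 6.** There is a partition of $V\times\mathcal F$ of load at most $4L^{12}$ in which all but at most $2N$ incidences belong to one-sided rectangles.

*Proof.* **Step 1: common ranges.** Let $F_v^-$ and $F_v^+$ be the earliest and latest members of $\mathcal F$ containing $v$. Call a pair $(v,F)$ *inner* if

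$$\min_Fx<x(v)<\max_Fx\qquad\text{and}\qquad t_{F_v^-}<t_F<t_{F_v^+}.$$

At most $2|\mathcal F|+2|V|$ incident pairs are not inner. Four applications of Lemma 4 give a partition of load at most $L^4$ in which each rectangle contains either only inner pairs or none. We refine the rectangles of the first kind.

Fix one of them. Choose numbers $x_0,x_1,t_0,t_1$ such that, for all its pairs,

$$\min_Fx<x_0<x(v)<x_1<\max_Fx,\qquad t_{F_v^-}<t_0<t_F<t_1<t_{F_v^+}.$$

For $i,j\in\{0,1\}$, make the following choices.

- Let $a_F^i\in\operatorname{relint}F$ satisfy $x(a_F^i)=x_i$, and put $y_F^i=y(a_F^i)$.
- Let $g_v^j$ be the convex combination of $h_{F_v^-}$ and $h_{F_v^+}$ whose $u$-coefficient is $t_j$. Let $q_v^j$ be its $y$-coefficient.

The function $g_v^j$ has $z$-coefficient 1, is nonnegative on $P$, and vanishes at $v$. Since $F\ne F_v^\pm$, we have

$$M_{ij}(v,F):=g_v^j(a_F^i)>0.$$

**Step 2: an identity.** Write

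$$x(v)=\lambda_0x_0+\lambda_1x_1,\qquad t_F=\kappa_0t_0+\kappa_1t_1,$$

where $\lambda_0+\lambda_1=\kappa_0+\kappa_1=1$. The $\lambda_i$ are positive and depend only on $v$. The $\kappa_j$ are positive and depend only on $F$. Put

$$g=\kappa_0g_v^0+\kappa_1g_v^1,\qquad Y=\lambda_0y_F^0+\lambda_1y_F^1-y(v),\qquad Z=\kappa_0q_v^0+\kappa_1q_v^1-q_F.$$

The affine function $g-h_F$ depends only on $x$ and $y$, and its $y$-coefficient is $Z$. Let $p\in F$ satisfy $x(p)=x(v)$. Subtracting the values of $g-h_F$ at $p$ and $v$, and using $g(v)=h_F(p)=0$, gives

$$Z\,(y(p)-y(v))=g(p)+h_F(v)\ge0.\tag{2}$$

Taking $p=\lambda_0a_F^0+\lambda_1a_F^1$ yields

$$YZ\ge\sum_{i,j}\lambda_i\kappa_jM_{ij}>0.\tag{3}$$

So $Y$ and $Z$ have the same nonzero sign. By (2), any subrectangle on which this sign is constant is one-sided.

**Step 3: a product lower bound.** The $x$-coordinate of $a_F^i$ is fixed, as are the $u$- and $z$-coefficients of $g_v^j$. Hence

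$$M_{ij}=(\text{a function of }v)+(\text{a function of }F)+q_v^jy_F^i.$$

Apply Lemma 5 four times, multiplying the load by at most $L^4$. Each resulting rectangle has constants $c_{ij},d_{ij}$ with

$$M_{ij}\ge|y_F^i-c_{ij}|\,|q_v^j-d_{ij}|.$$

Split its facets into four classes, according to which of $c_{i0},c_{i1}$ is nearer to $y_F^i$ for $i=0,1$. Split its vertices into four classes, according to which of $d_{0j},d_{1j}$ is nearer to $q_v^j$ for $j=0,1$. Break ties arbitrarily. This multiplies the load by at most 4.

On each new rectangle the nearer values are constants. Call them $c_i$ and $d_j$, and put

$$R=\sum_i\lambda_i|y_F^i-c_i|,\qquad R'=\sum_j\kappa_j|q_v^j-d_j|.$$

Then (3) gives $YZ\ge RR'$. Consequently, every pair satisfies

$$|Y|\ge R\quad\text{or}\quad|Z|\ge R'.\tag{4}$$

**Step 4: determining the sign.** Define

$$Y_i=\lambda_i(y_F^i-c_i)+\tfrac12\big(\lambda_0c_0+\lambda_1c_1-y(v)\big),$$
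$$Z_j=\kappa_j(q_v^j-d_j)+\tfrac12\big(\kappa_0d_0+\kappa_1d_1-q_F\big).$$

We have $Y_0+Y_1=Y$ and $|Y_0-Y_1|\le R$. Likewise $Z_0+Z_1=Z$ and $|Z_0-Z_1|\le R'$. Thus (4) implies that every pair satisfies

$$Y_0Y_1\ge0\quad\text{or}\quad Z_0Z_1\ge0.\tag{5}$$

Each of $Y_i/\lambda_i$ and $Z_j/\kappa_j$ is a function of $v$ plus a function of $F$. Four more applications of Lemma 4 therefore make the signs of $Y_0,Y_1,Z_0,Z_1$ constant on each rectangle.

By (5), these four signs determine the sign of $Y$ or the sign of $Z$. By (3), they determine both. So all these rectangles are one-sided. The total load is at most $L^4\cdot L^4\cdot4\cdot L^4$. ∎

## 4. Incidences in a one-sided rectangle

In this section $V\times\mathcal F$ is one-sided. Replacing $y$ by $-y$ if necessary, assume $\epsilon=1$.

### 4.1 Predicting the time of a facet from one vertex

**Lemma 7.** Let $F,A\in\mathcal F$. Suppose that $v,v'\in V\cap F$ and $v^*\in V\cap A$ satisfy $x(v)<x(v^*)<x(v')$. Then there are $p\in[v,v']$ and $p^*\in\operatorname{relint}A$ with $\pi(p)=\pi(p^*)$.

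*Proof.* Let $\phi$ and $\psi$ be the lower and upper boundary functions of the polygon $\pi(A)$. By condition 1 of one-sidedness, they are continuous and satisfy $\phi<\psi$ on $[x(v),x(v^*)]$. Let $\eta$ be the affine function whose graph passes through $\pi(v)$ and $\pi(v')$.

Condition 2 for $(v,A)$ gives $\eta(x(v))\le\phi(x(v))$. Condition 2 for $(v^*,F)$ gives $\eta(x(v^*))\ge y(v^*)$. This inequality is strict, since no three projected vertices are collinear. Also $y(v^*)\ge\phi(x(v^*))$, because $v^*\in A$.

Hence $(\eta-\phi)/(\psi-\phi)$ is nonpositive at $x(v)$ and positive at $x(v^*)$. It therefore takes a value in $(0,1)$. So $\pi([v,v'])$ meets $\operatorname{int}\pi(A)=\pi(\operatorname{relint}A)$. ∎

A sequence $\Pi=(B_1,\dots,B_s)$ of subsets of $V$ is a *block sequence* if, for $a<b$, every vertex of $B_a$ has smaller $x$-coordinate than every vertex of $B_b$. Let $\mathcal F_\Pi$ be the set of facets in $\mathcal F$ that contain a vertex of every block.

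A *threshold* is a real number $\tau$ different from all the times $t_F$. With respect to $\tau$, a facet is *early* if $t_F<\tau$ and *late* otherwise.

**Lemma 8.** For every block sequence $\Pi$ and threshold $\tau$, there are a function

$$\chi_{\Pi,\tau}:V\to\{\text{early},\text{late}\}$$

and a set $\mathcal E_{\Pi,\tau}$ of at most two facets with the following property. For each $F\in\mathcal F_\Pi\setminus\mathcal E_{\Pi,\tau}$, at most two blocks contain a vertex $v\in F$ at which $\chi_{\Pi,\tau}(v)$ is the wrong answer for $F$.

*Proof.* If the members of $\mathcal F_\Pi$ are all early or all late, take a constant function and $\mathcal E_{\Pi,\tau}=\varnothing$.

Otherwise let $A^-$ be the last early member and $A^+$ the first late member of $\mathcal F_\Pi$. Put

$$\mathcal E_{\Pi,\tau}=\{A^-,A^+\},\qquad\gamma=h_{A^+}-h_{A^-}.$$

The function $\gamma$ does not depend on $z$ and has positive $u$-coefficient. Let $\chi_{\Pi,\tau}(v)$ be "early" if $\gamma(v)>0$, and "late" otherwise.

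Let $F\in\mathcal F_\Pi\setminus\mathcal E_{\Pi,\tau}$, and let $v\in F\cap B_a$ and $v'\in F\cap B_b$ with $b\ge a+2$. It suffices to show that the answer is correct at $v$ or at $v'$.

Put $A=A^-$ if $F$ is early, and $A=A^+$ if $F$ is late. The facet $A$ has a vertex in $B_{a+1}$. Lemma 7 gives $p\in[v,v']$ and $p^*\in\operatorname{relint}A$ with the same projection. Then

$$0\le h_A(p)+h_F(p^*)=(h_A-h_F)(p)-(h_A-h_F)(p^*)=(t_A-t_F)\big(u(p)-u(p^*)\big).$$

If $F$ is early, then $t_A>t_F$. So $u(p)\ge u(p^*)$, and

$$\gamma(p)\ge\gamma(p^*)=h_{A^+}(p^*)>0.$$

Thus $\gamma$ is positive at $v$ or at $v'$.

If $F$ is late, then $t_A<t_F$. So $u(p)\le u(p^*)$, and

$$\gamma(p)\le\gamma(p^*)=-h_{A^-}(p^*)<0.$$

Thus $\gamma$ is negative at $v$ or at $v'$. ∎

### 4.2 Counting

We combine the predictions of Lemma 8 by majority vote.

**Proposition 9.** In a one-sided rectangle,
$$I(V,\mathcal F)\le(|V|+|\mathcal F|)\,e^{O(\ell(N))}.$$

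*Proof.* Put

$$K=\lceil\log_2L\rceil+1,\qquad r=2^{\lceil\sqrt{L/K}\rceil},\qquad D=\lceil\sqrt{LK}\rceil.$$

Then $r^D\ge N$. Place the elements of $V$, in increasing $x$-order, at distinct leaves of the complete ordered $r$-ary tree of height $D$.

A *pattern* consists of an internal node and 32 of its children. We regard it as the block sequence formed by the subsets of $V$ below those children. Each vertex belongs to a block of at most $Dr^{32}$ patterns.

**Step 1: rich sets.** Call $W\subseteq V$ *$0$-rich* if it is nonempty. For $k\ge1$, call it *$k$-rich* if there is a pattern such that $W\cap B$ is $(k-1)$-rich for each of its 32 blocks $B$. Supersets of $k$-rich sets are $k$-rich.

We claim that if $W$ lies below a node of height $n$ and is not $k$-rich, then

$$|W|\le32^nr^k.\tag{6}$$

This is clear for $n=0$ or $k=0$. Otherwise split $W$ among the $r$ children of the node. No part is $k$-rich, and at most 31 parts are $(k-1)$-rich. By induction on $n$,

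$$|W|\le31\cdot32^{n-1}r^k+r\cdot32^{n-1}r^{k-1}=32^nr^k.$$

**Step 2: a list for each vertex.** Fix a balanced binary search tree whose leaves are the facets of $\mathcal F$ in time order. Each internal node carries a threshold separating the times in its two subtrees. Every root-to-leaf path has at most $L$ thresholds.

Given a vertex $v$ and patterns $\Pi_1,\dots,\Pi_K$, each having $v$ in one of its blocks, perform the following search from the root.

- At a node with threshold $\tau$, record all facets in $\mathcal E_{\Pi_1,\tau},\dots,\mathcal E_{\Pi_K,\tau}$.
- Move to the early subtree if more than $K/2$ of the answers $\chi_{\Pi_k,\tau}(v)$ are "early". Otherwise move to the late subtree.
- On reaching a leaf, record its facet.

Let $\mathcal L(v)$ be the set of facets recorded in all these searches for $v$. Then

$$|\mathcal L(v)|\le(2KL+1)(Dr^{32})^K.\tag{7}$$

**Step 3: few vertices of a facet fail to list it.** Fix $F\in\mathcal F$ and put

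$$W_F=\{v\in V\cap F:F\notin\mathcal L(v)\}.$$

We show that $W_F$ is not $K$-rich. Suppose that it is, and put $W_0=W_F$. For $k=1,\dots,K$, do the following.

- Choose a pattern $\Pi_k$ witnessing that $W_{k-1}$ is $(K-k+1)$-rich.
- Choose one of its 32 blocks $B^{(k)}$ uniformly at random.
- Put $W_k=W_{k-1}\cap B^{(k)}$. This set is $(K-k)$-rich.

For every outcome, $W_K$ is nonempty and $F\in\mathcal F_{\Pi_k}$ for all $k$.

Let $\tau$ be a threshold on the path from the root to $F$. Call step $k$ *$\tau$-bad* if $F\notin\mathcal E_{\Pi_k,\tau}$ and $B^{(k)}$ contains a vertex of $F$ at which $\chi_{\Pi_k,\tau}$ is wrong for $F$. By Lemma 8, this has probability at most $2/32$, conditional on any outcome of the preceding steps.

Any prescribed $j$ steps are therefore all $\tau$-bad with probability at most $16^{-j}$. Hence

$$\Pr(\text{at least }K/2\text{ steps are }\tau\text{-bad})\le2^K16^{-K/2}=2^{-K}.$$

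Since $L2^{-K}<1$, some outcome has fewer than $K/2$ bad steps for every threshold on the path to $F$. Fix such an outcome, take $v\in W_K$, and run the search for $v,\Pi_1,\dots,\Pi_K$.

This search never records $F$, because $v\in W_F$. Suppose it is at an internal node on the path to $F$, with threshold $\tau$. Then $F$ lies in none of the sets $\mathcal E_{\Pi_k,\tau}$. Since $v$ lies in every $B^{(k)}$, each step that is not $\tau$-bad supplies a correct answer. A strict majority of the answers is therefore correct, and the search stays on the path to $F$.

By induction, the search reaches $F$ and records it. This is a contradiction.

**Step 4: conclusion.** Every incidence $(v,F)$ has $F\in\mathcal L(v)$ or $v\in W_F$. By (6) and (7),

$$I(V,\mathcal F)\le(2KL+1)(Dr^{32})^K\,|V|+32^Dr^K\,|\mathcal F|.$$

The logarithms of both coefficients are $O(\sqrt{LK}+K^2)=O(\ell(N))$. ∎

**Proof of Theorem 2.** Apply Proposition 9 to each one-sided rectangle supplied by Proposition 6. The lower facets contribute at most

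$$2N+4L^{12}N\,e^{O(\ell(N))}=Ne^{O(\ell(N))}$$

incidences. The same bound holds for the other facets. ∎

## 5. Proof of Theorem 1

We use three standard operations on 4-polytopes; see [E], [Z1, Example 8.41] and [Z3, §§5–6].

- **Stacking** on a facet with $f$-vector $(a,b,c)$ replaces it by pyramids over its 2-faces. This adds $(1,a,b,c-1)$ to the $f$-vector.
- **Truncating** a simple vertex creates a tetrahedral facet and adds $(3,6,4,1)$.
- **Gluing** two polytopes $P,R$ along tetrahedral facets is possible after a projective transformation. All other facets survive, and the resulting $f$-vector is $f(P)+f(R)-(4,6,4,2)$.

The next lemma is Ziegler's modification, with Theorem 2 as its input.

**Lemma 10.** For every 4-polytope $P$ there is a 4-polytope $\widetilde P$ with a simple vertex and a tetrahedral facet such that

$$0\le f_i(\widetilde P)-f_i(P)\le e^{O(\ell(\mu(P)))}\qquad(0\le i\le3).$$

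*Proof.* The statement is invariant under duality, so assume $\mu=f_0\le f_3$. Each facet hyperplane is spanned by four vertices. Hence $N=f_0+f_3\le\mu^4$, and $\ell(N)=O(\ell(\mu))$. By Theorem 2, some facet has $a$ vertices, where

$$a\le\frac{f_{03}}{f_3}\le\frac{2f_{03}}N\le e^{O(\ell(\mu))}.$$

Stack on this facet, adding at most $(1,a,3a-6,2a-5)$. Every 3-polytope has a 2-face with at most five vertices, so one new facet is a pyramid over such a polygon. Stack on that facet. This adds at most $(1,6,10,5)$ and creates a tetrahedral facet.

Finally, stack on this tetrahedron, adding $(1,4,6,3)$. The last new vertex is simple and lies in tetrahedral facets. Each face number has increased by at most $3a+10$. ∎

To prove Theorem 1, truncate a simple vertex of $\widetilde{P'}$ and glue $\widetilde{P''}$ onto the new facet. The resulting polytope $Q$ satisfies

$$f(Q)=f(\widetilde{P'})+f(\widetilde{P''})-(1,0,0,1).$$

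In particular, $\mu(Q)\ge\max(\mu(P'),\mu(P''))$. Adding the two estimates from Lemma 10 proves the theorem. ∎

## 6. Proof of Theorem 3

Let $\Lambda=H\cap\mathbb Z^4$ and

$$S=\{f(R)-(4,6,4,2):R\text{ is a 4-polytope with at least two tetrahedral facets}\}\subset\Lambda.$$

Gluing on such an $R$ leaves a tetrahedral facet available. So, starting from a polytope with a tetrahedral facet, we can add any nonnegative integer combination of elements of $S$ to its $f$-vector. In particular, $\operatorname{cone}(S)\subseteq\Gamma$.

The simplex, the pyramid over a triangular bipyramid, and the direct sum of two triangles give the elements

$$s_1=(1,4,6,3),\qquad s_2=(2,8,11,5),\qquad s_3=(2,9,14,7)$$

of $S$. They generate the group $\Lambda$, since $s_3-2s_1=(0,1,2,1)$ and $2s_1-s_2=(0,0,1,1)$. Thus $\Gamma$ is three-dimensional.

Lemma 10 and one further stacking turn any $P$ into a polytope with at least two tetrahedral facets, changing its $f$-vector by $o(|f(P)|)$. Hence $\Gamma$ is the closure of $\operatorname{cone}(S)$. Every interior point of $\Gamma$ is therefore interior to the cone of a finite subset of $S$.

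By compactness of the set of unit vectors in $\Gamma_0$, there are a finite set $S_0\subset S$ containing $s_1,s_2,s_3$ and a number $\delta>0$ such that

$$w\in\Gamma_0,\quad b\in H,\quad|b|\le\delta|w|\quad\Longrightarrow\quad w-b\in\operatorname{cone}(S_0).\tag{8}$$

Write $\mathbb NS_0$ for the set of nonnegative integer combinations of $S_0$. By a standard argument (compare [K]), there is $s^*\in\Lambda$ with

$$s^*+(\operatorname{cone}(S_0)\cap\Lambda)\subseteq\mathbb NS_0.\tag{9}$$

Indeed, rounding coefficients down writes each lattice point of the cone as an element of $\mathbb NS_0$ plus a lattice point in a fixed bounded set. Express each of these finitely many remainders as an integer combination of $S_0$. Then $s^*=m\sum_{s\in S_0}s$ works for sufficiently large $m$.

Now let $b_0$ be $0$ or $(1,0,0,1)$, and put

$$b=b_0+s^*+f(\widetilde P)-f(P)\in\Lambda.$$

By Lemma 10, the hypothesis on $|w|$ gives $|b|\le\delta|w|$ when $c(\Gamma_0)$ is large enough. By (8) and (9), $s^*+w-b\in\mathbb NS_0$. Therefore

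$$f(P)+w-b_0=f(\widetilde P)+(s^*+w-b)$$

is realized by successive gluings onto $\widetilde P$. ∎

## 7. Two further consequences

**Corollary 11.** Every 4-polytope $P$ has fatness at most $e^{O(\ell(\mu(P)))}$.

*Proof.* Summing $f_2(F)\le2f_0(F)$ over all facets gives $f_2\le f_{03}$. Dually, $f_1\le f_{03}$. Apply Theorem 2 with $N=f_0+f_3\le\mu(P)^4$. ∎

In particular, sufficiently large spheres from the family of fatness $\Omega(n^{1/12})$ in [EKZ] do not have the $f$-vector of any polytope.

The second consequence concerns an application in [ES], where the bound obtained for $N$ points in total is $O(N^{4/3})$.

**Corollary 12.** Among $N\ge3$ distinct points in $\mathbb R^3$, each coloured red or blue, the minimum red–blue distance occurs at most $Ne^{O(\ell(N))}$ times.

*Proof.* Scale this distance to 1. Add five distant red points so that the lifts $(p,|p|^2)$ of the red points form the vertex set $V$ of a 4-polytope. For a blue point $b$, the red points at distance 1 lift to the vertex set of a proper, possibly empty, face $G_b$.

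Faces with at most two vertices contribute at most $2N$ pairs. Every other $G_b$ is a 2-face or a facet. It arises from at most two blue points, since three noncollinear points lie on at most two unit spheres. Choose a facet containing each such $G_b$, obtaining a set $\mathcal F$ of at most $N$ facets.

In a 3-polytope with $a$ vertices, the vertex numbers of the 2-faces sum to less than $6a$. So the total number of pairs is at most $2N+14\,I(V,\mathcal F)$. Apply Theorem 2. ∎
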